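\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Jscr{\mathscr J}
\newcommand\Jst{J_{\rm st}}
\newcommand\Acal{\mathcal A}
\newcommand\Dcal{\mathcal D}
\newcommand\Rcal{\mathcal R}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title{The Oka principle for proper embeddings of tame families of Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth manifold of dimension $2n$, $T$ a finite CW complex, and $\Jscr=\{J_t\}_{t\in T}$ a tame family of Stein structures on $X$. We prove that for every $N\ge n+2$, and whatever the dimension of $T$, every formal family of proper embeddings $X\to\C^N$ can be deformed to a continuous family of proper $J_t$-holomorphic embeddings. Hence, in codimension at least two, the space of proper holomorphic embeddings of a Stein manifold is weakly homotopy equivalent to the space of formal ones. This reduces the embedding problem of Forstneri\v c and Sigur{\dh}ard\'ottir to topology. It follows that every tame family embeds in $\C^{[5n/2]+1}$, and that $\C^{2n+1}$ suffices if $n\le3$, if $X$ is parallelisable, or if $\dim T\le n+1$. The main tool is a parametric method for moving convex sets off sets of real codimension four by holomorphic automorphisms.
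\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth manifold of dimension $2n\ge2$, and let $J$ be a Stein structure on $X$. Then $(X,J)$ embeds properly holomorphically in $\C^{2n+1}$ by the theorem of Remmert, Narasimhan and Bishop (see \cite[Theorem 2.4.1]{F17}). For $n\ge2$ it embeds in $\C^{[3n/2]+1}$, by Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sch}. Forster's examples \cite{Forster} show that this cannot be improved for all $X$. In these theorems the dimension of the target is so large that every obstruction vanishes, and they do not describe the space of embeddings.

Forstneri\v c and Sigur{\dh}ard\'ottir \cite{FS} developed Oka theory for continuous families $\Jscr=\{J_t\}_{t\in T}$ of smooth Stein structures on $X$. They call $\Jscr$ \emph{tame} if the $J_t$-convex hulls of each compact set vary upper semicontinuously with $t$. They single out the question whether a tame family admits a continuous family of proper holomorphic embeddings in some $\C^N$, and whether one can take $N=2n+1$ \cite[Problem 10.2]{FS}. For families of open Riemann surfaces, proper holomorphic maps to $\C^2$ were found by Drinovec Drnov\v sek and Kali\v snik \cite{DK}.

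We show that in every codimension at least two the question is a topological one. The parameter space $T$ is always a finite CW complex, and families are smooth on $X$, with all derivatives continuous on $T\times X$.

\begin{definition}
A \emph{formal embedding} of $\Jscr$ in $\C^N$ is a pair $(F,\phi)$ of the following kind. The map $F:T\times X\to\C^N$ is proper, and each $F_t=F(t,\cdot)$ is a smooth embedding. Further, $\phi^s_t:TX\to\C^N$, $s\in[0,1]$, is a continuous family of fibrewise injective $\R$-linear maps such that $\phi^0_t=dF_t$ and $\phi^1_t$ is $J_t$-linear. The pair is \emph{holomorphic} on an open set if $\phi^s=dF$ there for all $s$. A \emph{deformation} is a formal embedding with parameter space $[0,1]\times T$.
\end{definition}

\begin{theorem}\label{th:main}
Let $\Jscr$ be tame and $N\ge n+2$. Every formal embedding $(F,\phi)$ of $\Jscr$ in $\C^N$ can be deformed to a holomorphic one, that is, to a proper map $T\times X\to\C^N$ which is a $J_t$-holomorphic embedding for every $t$.

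Assume that $(F,\phi)$ is holomorphic near a compact $\Jscr$-convex set $K\subset T\times X$, and for all $t$ in a neighbourhood of a closed set $Q\subset T$. Then the deformation can be chosen fixed over $Q$, holomorphic near $K$, and arbitrarily close to $F$ on $K$.
\end{theorem}

Tameness is necessary. Indeed, if $F$ is holomorphic then $|F_t|^2$ is a family of strongly plurisubharmonic exhaustion functions, and \cite[Theorem 5.5]{FS} applies.

Now fix one Stein structure. We give spaces of proper embeddings the topology of locally uniform convergence of all derivatives, together with uniform convergence of the extensions to the one point compactifications. Compact families are then exactly the jointly proper ones.

\begin{corollary}\label{cor:whe}
Let $X$ be a Stein manifold of dimension $n$, and let $N\ge n+2$. The inclusion of the space of proper holomorphic embeddings $X\hookrightarrow\C^N$ in the space of formal embeddings is a weak homotopy equivalence. If $N\ge2n+1$, these spaces are path connected.
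\end{corollary}

For example, every proper holomorphic embedding $\C\hookrightarrow\C^3$ is joined to a linear one by a proper isotopy of holomorphic embeddings, although it need not be equivalent to one under an automorphism.

Elementary obstruction theory now gives the following bounds.

\begin{theorem}\label{th:dim}
A tame family $\Jscr$ admits a continuous family of proper holomorphic embeddings in $\C^N$ in each of the following cases.
\begin{enumerate}[\rm (a)]
\item $N\ge n+2$ and $N\ge[(3n+\dim T)/2]+1$.
\item $N\ge[5n/2]+1$.
\item $N\ge2n+1$ and the bundle $TX\otimes_\R\C$ is trivial. This bundle is trivial if $n\le3$ or $X$ is parallelisable.
\end{enumerate}
\end{theorem}

Part (a) extends the Eliashberg--Gromov--Sch\"urmann theorem to families, and it gives $N=2n+1$ when $\dim T\le n+1$. In the remaining cases, Theorem \ref{th:main} turns the question about $2n+1$ into a problem of homotopy theory, which we have not solved.In the proof we alternately enlarge the part of $X$ on which $F$ is holomorphic, as in \cite{AFRW}, and the ball in $\C^N$ whose preimage lies in that part. General position cannot prevent self-intersections, because $\dim T$ is arbitrary. We use holomorphic automorphisms instead. In Section \ref{sec:thin} we show that a convex set can be moved off a family of sets of real codimension four, while staying almost fixed in a half-space. That result is proved by an induction on the dimension of the target which involves a single real parameter, and the induction therefore meets no topological obstruction. The result is then combined with a move that is not fibred over the cutting coordinate. Some such move is unavoidable in families. For instance, the lines through the origin sweep out $\C^N$, so no part of the target is avoided by all of them.

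We cut off a deformation across a thin strip by inserting a polynomial in one variable into a complete flow. This device occurs in the work of Buzzard and Hubbard \cite{BH} and Kusakabe \cite{Kus}, and in the recent local characterisations of Oka manifolds \cite{OAI,ADGWX}. Those characterisations concern maps and do not control injectivity. Hulls are controlled in Section \ref{sec:hulls}, using a theorem of Drinovec Drnov\v sek and Forstneri\v c \cite{DF}. The two enlargements occupy Sections \ref{sec:source} and \ref{sec:target}, and the proofs are completed in Section \ref{sec:proofs}.

\section{Hulls, tubes and handles}\label{sec:prelim}

We embed $T$ in some $\R^d$ as a neighbourhood retract, and extend our data by the retraction when convenient. We also write $F$ for the map $(t,x)\mapsto(t,F_t(x))$, and we identify a set $P\subset\C^N$ with $T\times P$. Hulls are taken fibrewise, and a compact set equal to its hull is \emph{holomorphically convex}. The word \emph{convex} alone has its geometric meaning. For a fixed Stein manifold $W$, the hull of a compact set in $\R^d\times W$ equals its hull in $\C^d\times W$. We use three standard facts; for the first see \cite[Lemma 5.4, Theorem 5.7]{FS}.
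\begin{enumerate}[(H1)]
\item Hulls of compact sets are compact and have bases of holomorphically convex neighbourhoods. Hence a hull stays in a given neighbourhood when the set is slightly perturbed.
\item A continuous function which is plurisubharmonic near the hull of $K$ has the same maximum on the hull as on $K$.
\item If $K$ is holomorphically convex and $L$ is a compact subset of a closed subvariety $V$, then the hull of $K\cup L$ lies in $K\cup V$.
\end{enumerate}
We fix a family $\rho=\{\rho_t\}$ of strongly $J_t$-plurisubharmonic exhaustion functions \cite[Theorem 5.5]{FS}.

\subsection*{Tubes}
Let $(F,\phi)$ be as in Theorem \ref{th:main}. By \cite[Theorem 6.1]{FS}, the map $\gamma=\phi^1(TX)$ to the Grassmannian is homotopic to a $\Jscr$-holomorphic map $\gamma'$. The homotopy can be taken fixed near $Q$, and holomorphic and small near $K$. Let $Z$ be the total space of the holomorphic bundle $\C^N/\gamma'$. Denote its fibrewise complex structure by $J_Z$, and identify $T\times X$ with its zero section.

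Choose a complement of $\gamma$ which is holomorphic near $K\cup(Q\times X)$. On compact sets such complements exist locally in $t$, and the corresponding splittings are patched by a partition of unity. Over $Q$ one passes to the limit using \cite[Theorem 7.2]{FS}. The complement is isomorphic to $Z$, holomorphically near $K\cup(Q\times X)$. Transporting it along $\phi^s$ gives a real complement $\sigma$ of $dF(TX)$.

The formula $G(x,v)=F(x)+\sigma(x)v$ defines a family of open embeddings of a neighbourhood of the zero section in $\C^N$. The path $\phi^s$ yields a homotopy $J^s$ of almost complex structures from $G^*\Jst$ to $J_Z$. Conversely, $(G,J^s)$ determines $(F,\phi)$ up to a contractible choice. From now on we work with such pairs, denoted simply by $G$, and we write $F=G|_{T\times X}$. When $G$ is moved by an isotopy $G^u$, we prolong $J^s$ by the path $(G^u)^*\Jst$. We may also deform $J^s$ with fixed ends.

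\begin{definition}
We say that $G$ is \emph{adapted} to a compact set $A\subset T\times X$ if $J^s=J_Z$ near $A$ in $Z$ for all $s$. In particular, $G$ is then holomorphic near $A$. We say that $G$ is \emph{good} over a compact set $D\subset T\times\C^N$ if it is adapted to the hull of $F^{-1}(D)$.

Let $G$ be adapted to a holomorphically convex set $L$, and let $F^{-1}(P)\subset\mathring L$ for a compact set $P$. A deformation is \emph{$(L,P)$-small} if every stage has these two properties and differs from $F$ on $L$ by less than a number which can be prescribed in advance.
\end{definition}

Goodness passes to subsets and to small neighbourhoods. If $G$ is good over a holomorphically convex set $D$, then $F^{-1}(D)$ is holomorphically convex by the Oka--Weil theorem. A holomorphic map close to $G$ near $A$ can be patched to $G$ by a cut-off function. We do this without further comment.

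\subsection*{The local model}
Fix $t_0\in T$ and $c\in\R$, and put $X_0=\{\rho_{t_0}<c\}$. We apply the parametric Hamilton theorem \cite[Theorem 3.1]{FS} on a larger sublevel set. It shows that, for $t$ near $t_0$, a family of diffeomorphisms close to the identity makes $J_t$ independent of $t$ near $\overline X_0$. The same holds for $Z$, because a holomorphic complement of $\gamma'_{t_0}$ is also a complement of $\gamma'_t$ there. The domain $X_0$ is Runge in $(X,J_t)$, since it lies in a sublevel set of $\rho_t$ on which its defining function is still plurisubharmonic.

This situation, with $T$ replaced by a small closed cube in $\R^d$, is the \emph{local model}. In it, mollification in $t$ preserves holomorphicity. We may thus assume, whenever we wish, that $G$ is smooth in $t$ on a given compact set.

\subsection*{Caps and handles}
Let $W$ be a Stein manifold, and let $L\subset W$ be compact and holomorphically convex. Starting from an arbitrarily small neighbourhood of $L$, one reaches a set containing any given compact set in finitely many steps of two kinds. The sets $A,A',A^+$ below are compact, strongly pseudoconvex, holomorphically convex neighbourhoods of $L$.

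A \emph{cap step} leads from $A$ to $A'\supset A$. There is a holomorphic chart $U$, with first coordinate $\zeta$, in which
\[
 B=A'\cap U\cap\{\re\zeta\ge0\}
\]
is compact, convex and disjoint from $L$. The function $\re\zeta$ takes all values in $[0,4]$ on $B$, and $A'\setminus A\subset B\cap\{\re\zeta>4\}$. Moreover, $L\cup C$ is holomorphically convex for every compact convex $C\subset B$.

A \emph{handle step} leads from $A^+$ to $A\cup\Sigma$. Here $A\Subset A^+$, $\Sigma$ is a compact totally real disc with boundary in $\mathring A$, and both $A\cup\Sigma$ and $A^+\cup\Sigma$ are holomorphically convex. The next step starts from a set in any prescribed neighbourhood of $A\cup\Sigma$.

This is the usual bumping method; see \cite[Sects.\ 3.11, 5.10, 5.11]{F17}. If $W$ is a ball in $\C^N$, one may take $U=\C^N$, with coordinates given by an automorphism. Indeed, by \cite[Theorem 1.3]{DFW}, an automorphism turns any boundary point of a polynomially convex, strongly pseudoconvex domain into a globally exposed, strongly convex point. (A disconnected set is first made connected by thin $1$-handles.) The resulting caps persist under $\mathscr C^2$-small changes of the domain, which is all that the method requires.

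\subsection*{Results that we quote}
By an \emph{automorphism} we mean a smooth family of holomorphic automorphisms of $\C^N$. In (R1)--(R4), $T$ is a cube.

(R1) \emph{The Anders\'en--Lempert theorem with parameters} (\cite{FR}, \cite[Theorem 4.1]{DFW}). Let $C\subset T\times\{\re z_1\ge0\}$ be compact with nonempty convex fibres, and let $P$ be a closed ball. Let $g$ be a family of injective holomorphic maps near $C$ such that $g(C)$ and $P$ are disjoint, with holomorphically convex union. Then there are automorphisms $\Psi$ with $\Psi(P)\subset\{\re z_1<-1\}$ for which $\Psi\circ g$ is arbitrarily close to the identity on a fixed neighbourhood of $C$. (For the required isotopy, shrink both sets within themselves and use that $T$ is contractible.)

(R2) \emph{The splitting lemma} \cite[Theorem 4.1]{F03}. Let $A,B$ be compact sets in a complex manifold such that $A\cup B$ has a Stein neighbourhood basis and $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. Every holomorphic map $\gamma$ close to the identity on a fixed neighbourhood of $A\cap B$ can be written as $\beta\circ\alpha^{-1}$ near $A\cap B$. Here $\alpha$ and $\beta$ are injective, holomorphic and close to the identity on fixed neighbourhoods of $A$ and $B$, and they depend continuously on $\gamma$.

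(R3) \emph{The h-principle for totally real embeddings} (\cite[Sect.\ 2.4.5]{Gromov}, \cite[Sect.\ 19.4]{EM}). Let $J$ and $J'_t$ be almost complex structures on $W$, joined by a homotopy which is constant near a closed set $Y\subset T\times W$. Let $\Sigma$ be a compact $J$-totally real disc with $T\times b\Sigma\subset Y$. Then there is a family of diffeotopies, supported near $T\times\Sigma$ and off $Y$, whose end $h$ satisfies $h^*J'=J$ along $\Sigma$. The induced homotopy from $J$ to $h^*J'$ can be deformed, relative to its ends and a neighbourhood of $Y$, to be constant along $\Sigma$. (The h-principle moves $\Sigma$. One then twists a tubular neighbourhood.)

(R4) \emph{Mergelyan's theorem} (\cite[Theorem 3.8.1]{F17}, \cite[Theorem 20]{FFW}). Let $K_0$ and $S=K_0\cup\Sigma_0$ be holomorphically convex in a Stein manifold, where $\Sigma_0$ is a compact piece of a totally real disc. Let $g$ be a smooth map to a Stein manifold which is holomorphic near $K_0$ and satisfies $\bar\partial g=0$ on $\Sigma_0$. Then $g$ is a $\mathscr C^1$ limit of maps which are holomorphic near $S$ and equal to $g$ outside a given neighbourhood of $S$. The convergence is smooth along $\Sigma_0$. (Normal derivatives are captured by thickening $\Sigma_0$ to maximal dimension, and the approximant is patched to $g$ by Whitney extension.) The result holds for compact families $S\subset T\times W$, by a partition of unity in $t$ and a holomorphic retraction onto the target.

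(R5) \emph{Proper maps avoiding a ball.} Let $\Omega$ be a smoothly bounded, strongly pseudoconvex, relatively compact domain in a Stein manifold of dimension less than $m$. Let $\beta\subset\C^m$ be a closed ball. Every holomorphic map $\overline\Omega\to\C^m\setminus\beta$ is a locally uniform limit on $\Omega$ of proper holomorphic maps $\Omega\to\C^m$ which omit $\beta$. This is \cite[Theorem 1.1(b)]{DF} for the target $\C^m\setminus\beta$. The function used there is the quadratic defining function of $\beta$, which has no critical points in the target.

\section{Moving convex sets off thin sets}\label{sec:thin}

Let $k\ge2$. We write points of $\R^d\times\C^k$ as $(t,\zeta,w)$, with $\zeta\in\C$ and $w\in\C^{k-1}$, and we put $\pi(t,\zeta,w)=(t,\zeta)$. An automorphism is \emph{vertical} if it preserves $\zeta$.

\begin{definition}
A set $E\subset\R^d\times\C^k$ is \emph{thin} if it is covered by countably many smooth submanifolds $Y$ of codimension $4$ such that each fibre of $Y\to\R^d$ contains only countably many critical points.

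For $k\ge3$, a thin set $E$ is \emph{in general position} if the following holds for every $t$ and every horizontal or vertical line $\ell\subset\C$. The set $E_t\cap\{\zeta\in\ell\}$ is thin in $\ell\times\C^{k-1}\cong\R\times\C^{k-1}$. For $k=2$ we impose no condition.
\end{definition}

Thinness is preserved by automorphisms, and general position by vertical ones. A smooth family of submanifolds of codimension at least $4$ is thin.

\begin{lemma}\label{lem:gp}
If $E$ is thin, then $\Psi(E)$ is in general position for a residual set of $\Psi\in{\rm Aut}(\C^k)$.
\end{lemma}

\begin{proof}
Let $Y$ be one of the submanifolds. Discarding countably many points in each fibre, we may assume that it is submersive over $\R^d$. Its fibres $Y_t$ have dimension $m=2k-4$.

Put $r=d+3$. The $r$-tuples of distinct points in a common fibre form a manifold of dimension $d+rm$. A point is critical for $\zeta|_{Y_t}$ if and only if $\re(e^{i\theta}d\zeta)$ vanishes there on $TY_t$ for some angle $\theta$. Consider tuples of critical points with the same value of $\zeta$. With the $r$ angles as additional variables, they are given by $2(r-1)+rm$ equations in $d+rm+r$ variables. Tuples of critical points of $\re\zeta$ with a common value are given by $r-1+rm$ equations in $d+rm$ variables, and likewise for $\im\zeta$. In each case there are more equations than variables.

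Replace $\zeta$ by $\zeta+p$, where $p$ is a polynomial of degree less than $2r$. The equations are submersive in $p$, since $p$ has arbitrary $1$-jets at $r$ points and every real linear form is the real part of a complex one. By Sard's theorem they have no solution for almost every $p$. For small $p$, the map $(\zeta+p,w)$ is approximable by automorphisms on a large ball \cite{FR}. Hence, on each compact set of tuples, there is no solution for a dense open set of automorphisms.

By Baire's theorem, after a generic automorphism each of $\zeta$, $\re\zeta$, $\im\zeta$ has fewer than $r$ critical points on each of its level sets in each $Y_t$. Thus $Y_t\cap\{\zeta\in\ell\}$ is a manifold of dimension $2k-5$ outside a finite set, and each fibre of its projection to $\ell$ has finitely many critical points.
\end{proof}

We shall use the following remark. Let $S$ be a compact set with convex fibres over a real base $\R^m$, and let $E$ be a compact set disjoint from it. By fibrewise separation and compactness, there are finitely many real linear functions $\ell_i$ on the fibre, and real polynomials $h_i$ on the base, such that
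\begin{equation}\label{eq:poly}
 S\subset\bigcap_i\{\ell_i<h_i\},\qquad E\cap\bigcap_i\{\ell_i\le h_i\}=\varnothing .
\end{equation}
A partition of unity and the Weierstrass theorem then give a polynomial section which lies in $\bigcap_i\{\ell_i<h_i\}$ over the projection of $S$.

\begin{proposition}\label{prop:H}
Let $E\subset\R^d\times\C^k$ be a compact thin set in general position, and let $S\subset\{\re\zeta\ge0\}$ be compact. Let $S^0$ be the set over $\pi(S)\cap\{\re\zeta=0\}$ whose fibres are the convex hulls of the sets $S_{t,\zeta}\cup\{0\}$. Assume that $E$ misses $S^0$ and $\pi(S)\times\{0\}$.

Then $E$ has a neighbourhood $E^*$ with the following property. For every compact $M\subset\{\re\zeta\le0\}$ there is a vertical automorphism $\Theta$, arbitrarily close to the identity on $M$ and holomorphic in $t\in\C^d$, such that $\Theta(S)\cap E^*=\varnothing$.
\end{proposition}

By conjugation, the zero section may be replaced by the graph of any polynomial in $\zeta$ with coefficients depending on $t$. We call this graph the \emph{centre}.

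\begin{proposition}\label{prop:C}
Let $E,S\subset\R\times\C^k$ be disjoint compact sets, where $E$ is thin and $S$ has convex fibres. Let $e$ be a coordinate vector in $\C^k$. There is an automorphism $\Phi$, arbitrarily close to the identity on $S$ and holomorphic in $t\in\C$, such that $\Phi(S+\C e)\cap E=\varnothing$.
\end{proposition}

We prove both propositions by induction on $k$, in three steps.

\begin{proof}[Proof of Proposition \ref{prop:H} for $k=2$]
Here and in the general case, only the part of $E$ over a small neighbourhood of $\pi(S)$ matters. We may therefore assume that $E$ misses $\{w=0\}$. For $\eta>0$ put
\[
 \widehat S=\{(t,\zeta,sw+v):(t,\zeta,w)\in S,\ 0\le s\le1,\ |v|\le\eta\}.
\]
If $\eta$ and $r>0$ are small, then $\widehat S\cap\{\re\zeta\le r\}$ misses $E$.

The fibres of $E$ are countable. So for each $t_0$ there is a closed vertical strip in $\{0<\re\zeta<r\}$ over which $E_t$ is empty for all $t$ near $t_0$. Choose finitely many such strips and a corresponding partition of unity $\chi_i(t)$. By Runge's theorem, choose polynomials $\psi_i(\zeta)$ which, on a large disc, are close to $0$ to the left of the $i$-th strip and close to $1$ to its right. Let $\Theta$ multiply $w$ by $\exp(-\lambda\sum\chi_i(t)\psi_i(\zeta))$, where $\lambda$ is large and fixed before the $\psi_i$.

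If $\chi_i(t)\ne0$, there is nothing to avoid over the $i$-th strip. Elsewhere in $\{\re\zeta\le r\}$ the factor is close to $[0,1]$, so the image lies in $\widehat S$. For $\re\zeta\ge r$ the image is close to $\{w=0\}$. Hence $\Theta(S)$ misses a neighbourhood of $E$ which does not depend on the precision of the $\psi_i$. Finally, approximate the $\chi_i$ by polynomials.
\end{proof}

\begin{proof}[Proposition \ref{prop:H} implies Proposition \ref{prop:C} for the same $k$]
Let $S'$ be compact with convex fibres, and suppose that $S'\cap\{\ell\le h\}$ misses $E$, with $\ell,h$ as in \eqref{eq:poly}. We claim that there is an automorphism $\Theta$, close to the identity on this part, with $\Theta(S')\cap E=\varnothing$.

By an affine change of coordinates, assume that $\ell-h=\re\zeta$. By Lemma \ref{lem:gp}, assume that $E$ is in general position. Apply the remark above to $S'\cap\{\re\zeta=0\}$, over the base with coordinates $(t,\im\zeta)$. This gives a polynomial centre for which the hypothesis on $S^0$ holds. Since $d=1$, the set $E$ has dimension at most $2k-3$, so after adding a small generic constant the whole centre misses $E$. Proposition \ref{prop:H} now proves the claim. Note that $\Theta$ is vertical in the original coordinates if $\ell=\pm\re\zeta$ or $\pm\im\zeta$, $h$ is constant, and $E$ was already in general position.

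We may assume that $e$ is the $\zeta$-direction. Let $S$ lie in the interior of $I\times\Delta\times B$, where $I$ is an interval, $\Delta$ a square and $B$ a ball. Intersect this set with the half-spaces \eqref{eq:poly}. Remove the inequalities one at a time by the claim, each time replacing $E$ by $\Theta^{-1}(E)$. After this, $E$ misses $I\times\Delta\times B$.

Put $E$ in general position, and choose a square $\Delta'\supset\Delta\cup\zeta(E)$. Enlarge $\Delta$ to $\Delta'$ by four more applications of the claim. These automorphisms are vertical, so they preserve both general position and the set $\zeta(E)$. Hence the final set $E$ misses $I\times\C\times B$. Let $\Phi$ be the composition of all the automorphisms used.
\end{proof}

\begin{proof}[Proposition \ref{prop:C} for $k-1$ implies Proposition \ref{prop:H} for $k\ge3$]
Write $S^r=S\cap\{\re\zeta\le r\}$. We shall find a number $r>0$, vertical holomorphic $\C$-actions $g^1,\dots,g^p$ on $\C^k$, and continuous functions $\tau_l(t)\ge0$. With $H_0={\rm Id}$ and $H_l=g^l_{\tau_l}\circ H_{l-1}$, they will satisfy the following conditions.
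\begin{enumerate}[(i)]
\item All the sets $H_l(S^r)$ miss $E$, and so does $H_p(S)$.
\item The part of $H_{l-1}(S^r)$ over ${\rm supp}\,\tau_l$ has a neighbourhood whose complete $g^l$-orbits miss a neighbourhood of $E$.
\end{enumerate}
The list consists of nonlinear actions, which shrink $S^r$, followed by linear ones. We choose the linear ones first.

\emph{The linear actions.} For each $t_0$, the set $E^{t_0}=E_{t_0}\cap\{\re\zeta=0\}$ is thin, so its dimension is at most $2k-5$. Its image under $w\mapsto[w]\in\mathbb P^{k-2}$ therefore has measure zero. Choose a basis $v_1,\dots,v_{k-1}$ of $\C^{k-1}$ whose directions avoid this image. There is an $r_0>0$ such that $E$ has no point with $t$ near $t_0$, $|\re\zeta|\le r_0$ and ${\rm dist}(w,\C v_j)\le r_0$. Let the $j$-th action multiply $v_j$ by $e^{-\tau}$ and fix the other basis vectors.

Choose finitely many such $t_0$, with a common $r_0$ and a partition of unity $\chi_i$. For each $i$ in turn, list its $k-1$ actions, all with the time $\lambda\chi_i(t)$. The product of the whole list is multiplication by $e^{-\lambda}$. The partial products have norms bounded by a constant $C$ which is independent of $\lambda\ge0$.

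\emph{The nonlinear actions.} Let $S^0(\eta)$ be the closed $\eta$-neighbourhood of $S^0$ in the variable $w$. Fix $\eta\le r_0/2C$ such that $S^0(3\eta)$ misses $E$. Let $|w|\le R$ on $S\cup S^0(3\eta)$. Choose $\theta>0$, then $m\in\mathbb N$, then $\epsilon>0$, such that
\[
 \theta R\le\eta/2,\qquad e^{-m\theta}R\le\eta/2,\qquad 2\epsilon(d+1)m(k-1)\le\eta/2 .
\]

Fix $t_0$ and $j$. Apply Proposition \ref{prop:C}, with the real parameter $\im\zeta$, to $E^{t_0}$, $S^0(3\eta)_{t_0}$ and the $j$-th coordinate direction. As the result is holomorphic in the parameter, it defines a vertical automorphism $\Phi$ of $\C^k$. We may assume that $\Phi$ is $\epsilon$-close to the identity on $S^0(3\eta)_{t_0}$.

Let $\delta^j_\tau$ multiply $w_j$ by $e^{-\tau}$, and put $g_\tau=\Phi\circ\delta^j_\tau\circ\Phi^{-1}$. On $S^0(\eta)_{t_0}$ we have $|g_\tau-\delta^j_\tau|<2\epsilon$ for $0\le\tau\le\theta$. Let $\pi_j$ be the projection that forgets $w_j$. The orbits of $g$ lie in the fibres of $\pi_j\circ\Phi^{-1}$, and this map sends $S^0(\eta)_{t_0}$ and $E_{t_0}$ to disjoint compact sets. Both properties persist, with $\widehat S\cap\{\re\zeta\le r\}$ in place of $S^0(\eta)$, for small $r\le r_0$ and all $t$ near $t_0$.

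Choose finitely many such $t_0$, with a common $r$ and a partition of unity $\chi'_i$ of multiplicity at most $d+1$. A \emph{round} consists of all their actions, with the times $\theta\chi'_i(t)$. Our list begins with $m$ rounds. If each $g$ were replaced by its $\delta^j$, a round would be multiplication by $e^{-\theta}$, and it would move points by at most $\eta/2$ on the way. The accumulated error is at most $\eta/2$. Hence $S^r$ stays in $\widehat S$ during the rounds, and it ends in $\{|w|\le\eta\}$. During the linear actions it stays in $\{|w|\le r_0/2\}$. This gives (ii) and the first part of (i). The second part of (i) holds for large $\lambda$, since $E$ misses $\{w=0\}$.

\emph{Cutting off.} Fix a compact neighbourhood $E^*$ of $E$ for which (i) and (ii) hold. Put $a_l=lr/p$. Let $\psi_l(\zeta)$ be a polynomial which, on a large disc, is close to $0$ for $\re\zeta\le a_{l-1}$ and close to $1$ for $\re\zeta\ge a_l$. Define
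\[
 \Theta_0={\rm Id},\qquad \Theta_l=g^l_{\tau_l(t)\psi_l(\zeta)}\circ\Theta_{l-1}.
\]
We claim that the $\psi_l$ can be chosen so that $\Theta_l$ has three properties: it is as close as we wish to the identity on $M$, it is as close as we wish to $H_l$ on $S\cap\{\re\zeta\ge a_l\}$, and it maps $S^{a_l}$ off $E^*$.

Suppose that this holds for $l-1$. We choose $\psi_l$ after $\Theta_{l-1}$, so that the new factor is close to the identity on the compact set $\Theta_{l-1}(M\cup S^{a_{l-1}})$. For $a_{l-1}\le\re\zeta\le a_l$ the value of $\psi_l$ is irrelevant, by (i) and (ii). For $\re\zeta\ge a_l$ the new factor is close to $g^l_{\tau_l}$. This proves the claim. Take $\Theta=\Theta_p$, and approximate the $\tau_l$ by polynomials.
\end{proof}

When $d$ is large, a centre as in Proposition \ref{prop:H} need not exist. The next lemma creates one. We are given a closed set $E\subset T\times\C^N$, the \emph{obstacle}, where $T$ is a cube and $N\ge3$. A compact set is \emph{free} if it misses $E$.

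Fix a compact set $M$. A \emph{move} consists of a neighbourhood $E^*$ of $E$ and of automorphisms $\Xi$ arbitrarily close to the identity on $M$. It is essential that $E^*$ does not depend on the precision. We pick one such $\Xi$, and the new obstacle may be any closed subset of $\Xi^{-1}(E^*)$. If $E^*$ is small, a given free subset of $M$ stays free.

\begin{lemma}\label{lem:moves}
Let $B\subset\C^N$ be compact and convex. Let $h:T\to\R$ be a smooth function such that each hyperplane $\{\re\zeta=h(t)\}$ meets the interior of $B$. Assume that the set $B^0=(T\times B)\cap\{\re\zeta=h\}$ is free, and let $M\subset\{\re\zeta\le h\}$ be compact. Then three moves make $B^+=(T\times B)\cap\{\re\zeta\ge h\}$ free.

The second and third moves are vertical. They require that the part of the current obstacle over a fixed disc in the $\zeta$-plane be compact, thin and in general position.
\end{lemma}

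\begin{proof}
By a translation depending on $t$, assume that $h=0$. Let $\Delta_t\subset\C$ be the projection of the translated set $B$. By the remark at \eqref{eq:poly} and a vertical translation, we may assume that the fibrewise convex hull of $B^0$ and the zero section over $\pi(B^0)$ is free. Add this set to $M$.

Let $\Gamma=\pi(B^+)\times\{0\}$. For small $\delta>0$ the set $\Gamma'=\Gamma\cap\{\re\zeta\le4\delta\}$ is free, and there is a smooth function $a_t\in\Delta_t$ with $\re a_t=3\delta$. Put $\zeta'=\zeta+bw_1$, with $b>0$ so small that $M\subset\{\re\zeta'\le\delta\}$. Let $R=\max_t{\rm diam}(\Delta_t)/b$.

The first move preserves $\zeta'$ and multiplies $w$ by $e^{-\lambda\psi(\zeta')}$. Here $\psi$ is close to $0$ for $\re\zeta'\le\delta$, and close to $1$ for $\re\zeta'\ge2\delta$. This map fixes $\Gamma$ pointwise. For large $\lambda$ it sends the set
\[
 V=\{(t,\zeta',w):\zeta'\in\Delta_t,\ 2\delta\le\re\zeta'\le4\delta,\ |w|\le R\}
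\]
into a small neighbourhood of $\Gamma'$. After the move, $\Gamma'$ and $V$ are free.

For the second move, apply Proposition \ref{prop:H} to $S=\Gamma\cap\{\re\zeta\ge3\delta\}$, with the cut at $\re\zeta=3\delta$. As the centre take $w=((a_t-\zeta)/b,0,\dots,0)$. On the centre we have $\zeta'=a_t$, so it lies in $V$ over $\pi(S)$. On a segment from a point $(\zeta,0)$ of the cut to the centre, $\zeta'$ runs from $\zeta$ to $a_t$. These segments therefore lie in $V$ as well. We take $\Theta$ close to the identity on $M$ and on $\Gamma\setminus S$. After this move all of $\Gamma$ is free.

The third move is given by Proposition \ref{prop:H} for $S=B^+$, with the centre $w=0$.
\end{proof}

\section{Hulls of generic families}\label{sec:hulls}

In this section we work in the local model.

\begin{lemma}\label{lem:hull}
Let $M\subset A$ be holomorphically convex compact sets in $T\times X_0$, and let $P$ be a closed ball. Assume that $G$ is holomorphic near $A$ and that $A\cap F^{-1}(P)\subset M$. Let $U$ be a neighbourhood of $P\cup F(M)$. After an arbitrarily small perturbation of $G$ which is holomorphic near $A$, the hull of $P\cup F(M)$ lies in $U$.
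\end{lemma}

\begin{proof}
Choose a continuous, fibrewise plurisubharmonic function $u\ge0$ on $Z|_{T\times X_0}$ which vanishes near $M$ and whose zero set is mapped into $U$ by $G$. Let $A^+$ be a small holomorphically convex neighbourhood of $A$. Let $W$ be a thin neighbourhood of $A^+$ in $Z$, and let $P^+\subset U$ be a small neighbourhood of $P$. The function $u\circ G^{-1}$ on $G(W)$ extends by zero to $P^+$. By (H2), it suffices to bring the hull into $G(W)\cup P^+$.

All the hulls concerned lie in a fixed compact set. Cover the part of that set outside $G(W)\cup P^+$ by finitely many closed balls in $\C^{d+N}$ which miss $P\cup F(A^+)$. By (H1) we may deal with the balls one at a time, shrinking $A^+$ slightly each time. Let $\beta$ be one of them.

By Oka--Weil approximation we may assume that $F$ is holomorphic in $(t,x)\in\C^d\times X_0$. Let $\Omega$ be a strongly pseudoconvex neighbourhood of $A^+$ in this space such that $F(\overline\Omega)$ misses $\beta$. By (R5), the map $(t,x)\mapsto(t,F_t(x))$ is approximated by a proper map $(t',F'):\Omega\to\C^{d+N}$ which omits $\beta$. Its image $V$ is a closed subvariety.

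Near $A^+$, compose this map with the inverse of $(t,x)\mapsto(t'(t,x),x)$. We obtain a family $F''$ close to $F$ with $F''(M)\subset V$. By (H3), the hull of $P\cup F''(M)$ misses $\beta$. Add $F''-F$ to $G$.
\end{proof}

The next lemma is a version for families of results of L\o w and Wold \cite{LW} and Arosio and Wold \cite{AW}. The fibres of $I$ may be singular.

\begin{lemma}\label{lem:real}
Let $K\subset\R^d\times X_0$ be compact and holomorphically convex. Let $I\subset\R^d\times X_0$ be a compact set such that $I\setminus K$ lies in a smooth submanifold $I'$ of dimension at most $d+n-2$. Assume that the spaces $TI'\cap TX_0$ are totally real. Let $V$ be a neighbourhood of $K\cup I$.

Then there is an arbitrarily $\mathscr C^\infty$-small diffeomorphism $h$ of $\R^d\times X_0$, supported in a given open set containing $I\setminus K$, such that the hull of $K\cup h(I)$ lies in $V$.
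\end{lemma}

\begin{proof}
Let $K_0\subset V$ be a holomorphically convex neighbourhood of $K$. As above, it suffices to exclude from the hull one holomorphically convex compact set $\beta$ which misses $K_0\cup I$.

The manifold $I'$ is totally real in $\C^d\times X_0$. Locally it lies in a totally real submanifold of $\R^d\times X_0$ of dimension $d+n$, in which it has codimension at least two. Cover $I\setminus\mathring K_0$ by small compact pieces $I_1,\dots,I_m$. Choose each $I_j$ in the interior of a small compact piece $S_j$ of such a submanifold, so that $\beta\cup S_j$ is holomorphically convex. There is a smooth submersion $u_j:S_j\to\C$ which vanishes on $I_j$. These properties survive small perturbations.

Suppose that $K_{j-1}$ is a holomorphically convex neighbourhood of $K\cup(I\cap K_0)\cup I_1\cup\dots\cup I_{j-1}$ which misses $\beta$. (For $j=1$, enlarge $K_0$ slightly.) By Mergelyan's theorem there is a holomorphic function $u$ on $\C^d\times X_0$ which is close to $1$ on $\beta$ and smoothly close to $u_j$ on $S_j$. A small diffeomorphism of $S_j$ moves $I_j$ into $\{u=0\}$. Extend it to $\R^d\times X_0$, and apply it to $I$.

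By (H3), the hull of $K_{j-1}\cup I_j$ now misses $\beta$. Let $K_j$ be a small holomorphically convex neighbourhood of this hull. After $m$ steps the proof is complete.
\end{proof}

\section{Enlarging the source}\label{sec:source}

In this section and the next we work in the local model. We are given a closed set $Q\subset T$ over which the desired conclusion already holds, and we want the deformation to be fixed near $Q$. For this it suffices that, for $t$ near $Q$, all stages of each step have the property required at the end of that step. We can then multiply the deformation parameter by a function of $t$ which vanishes on a smaller neighbourhood of $Q$.

In each step, $Q_1\Subset Q_2$ are closed neighbourhoods of $Q$ over which the conclusion holds. We fix a smooth function $\kappa:T\to[0,1]$ which equals $0$ near $Q$ and $1$ off $Q_1$.

\begin{proposition}\label{prop:source}
Let $L\subset X_0$ be compact and holomorphically convex, and let $P$ be a closed ball or empty. Assume that $G$ is adapted to $(T\times L)\cup(Q\times\overline X_0)$, and that $F^{-1}(P)\subset T\times\mathring L$. For every compact $L'\subset X_0$ there is a $(T\times L,P)$-small deformation, fixed near $Q$, whose end is adapted to $T\times L'$.
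\end{proposition}

\begin{proof}
We proceed by caps and handles in $X_0$.

\emph{A handle step.} Let $G$ be adapted to $T\times A^+$. Apply (R3) in $Z$ to the structures $J_Z$ and $G^*\Jst$, relative to $(T\times A^+)\cup(Q_1\times Z)$. Replace $G$ by $G\circ h$. The support of $h$ is mapped off $P$. Now $\bar\partial G=0$ along $\Sigma$, and $J^s$ is constant there. By (R4), a $\mathscr C^1$-small perturbation makes $G$ holomorphic near $T\times(A^+\cup\Sigma)$. The homotopy $J^s$ is small near this set, so it can be made constant there.

\emph{A cap step.} Let $G$ be adapted to $\Acal=(T\times A)\cup(Q_2\times A')$. Trivialise $Z$ over the chart $U$. This gives coordinates $z=(\zeta,w)$ with values in $\C^N$, in which the cap $B$ is convex. For $a\ge0$, let $A_a$ be $A'$ with $B\cap\{\re\zeta>a\}$ removed. Put
\[
 C=\Acal\cap(T\times B)\cap\{t\in Q_2\ \text{or}\ \re\zeta\le4\}.
\]
The fibres of $C$ are convex.

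Apply Lemma \ref{lem:hull} with $M=(T\times L)\cup C$. The hull of $P\cup F(M)$ then splits into two parts. The part containing $F(C)$ lies in a tubular neighbourhood in which $F(C)$ is holomorphically convex. By the Oka--Weil theorem, $P\cup F(C)$ is holomorphically convex.

By (R1) there is an automorphism $\Psi$ such that $\Psi\circ G$ is arbitrarily close to $z$ on a fixed neighbourhood of $C$. Apply (R2) to the pair $(A_1,B)$ in $Z$, and write $\Psi\circ G=\beta\circ\alpha^{-1}$. The maps $\Psi\circ G\circ\alpha$ and $\beta$ glue to a family $g$ of local biholomorphisms near $T\times A'$. Put $\Acal^-=(T\times A_{5/2})\cup(Q_1\times A')$. Then:
\begin{enumerate}[(a)]
\item $g$ is injective and close to $z$ near $T\times B$;
\item $\Psi^{-1}\circ g$ is close to $G$ near $\Acal^-$;
\item $\Psi(P)\subset\{\re\zeta<-1\}$.
\end{enumerate}
It remains to separate the image of $B$ from the obstacle $E=g(T\times A_0)$.

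Let $B^*$ be a small convex neighbourhood of $B$ in $\C^N$, and choose $h_1$ between $\max_B\re\zeta$ and $\max_{B^*}\re\zeta$. Let $h:T\to[3,h_1]$ be smooth, with $h=3$ off $Q_2$ and $h=h_1$ on $Q_1$. The map $g$ is injective on a neighbourhood of $(T\times A_0)\cup C$, and close to $z$ on a neighbourhood of $T\times B$. These neighbourhoods do not depend on the precision. Hence, if $B^*$ is small and the precision high, the set
\[
 (T\times B^*)\cap\{2\le\re\zeta\le h\}
\]
is free, and $g(T\times B)$ lies in the interior of $T\times B^*$.

Apply Lemma \ref{lem:moves} to $B^*$. Take for $M$ a set containing this slab and neighbourhoods of $\Psi(P)$ and of $g(\Acal^-\cap(T\times B))$. We realise each move $\Xi$ by gluing. By (R2), write $g^{-1}\circ\Xi^{-1}\circ g=\beta\circ\alpha^{-1}$ near $A_1\cap B$. Replace $g$ by the map
\[
 \Xi^{-1}\circ g\circ\alpha\ \text{ near }T\times A_1,\qquad g\circ\beta\ \text{ near }T\times B,
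\]
and replace $\Psi$ by $\Xi^{-1}\circ\Psi$.

Since $E^*$ is fixed before the precision, we can ensure that $g\circ\alpha(T\times A_0)\subset E^*$. Thus the new obstacle is one allowed by the move, and (a)--(c) persist. Before the second and third moves we mollify $g$ in $t$ and apply Lemma \ref{lem:gp}. The obstacle is thin, because $2(N-n)\ge4$.

After the three moves, $(T\times B^*)\cap\{\re\zeta\ge2\}$ is free. We check that $g_t$ is injective on $A'$. By (a) and (b) it is injective on $B$ and on $A_{5/2}$. Let $x\in A_0$ and $y\in B\setminus A_{5/2}$. Then $g_t(y)$ lies in the free set by (a), so $g_t(y)\ne g_t(x)$. Hence $G'=\Psi^{-1}\circ g$ is a family of holomorphic embeddings near $T\times A'$. It is close to $G$ near $\Acal^-$, and $G'(T\times B)$ misses $P$ by (a) and (c).

We now join $G$ to $G'$. Choose an interior point of $B$ with $\re\zeta=1$. Take the vector field directed towards this point, multiplied by a cut-off function which is supported near $B\cap\{\re\zeta\ge1\}$ and positive on $B\cap\{\re\zeta>1\}$. Run its flow for a time proportional to $\kappa(t)$. This gives an isotopy $r^s$ which maps $T\times A'$ and $\Acal^-$ into themselves, with $r^1(T\times A')\subset\Acal^-$.

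Consider the path $G\circ r^s$, followed by the segment from $G\circ r^1$ to $G'\circ r^1$, followed by $G'\circ r^{1-s}$. This is an isotopy of embeddings near $T\times A'$. Extend it to a compactly supported diffeotopy of $\C^N$ which is small during the middle stage and supported off $P$ during the other two. Composing $G$ with this diffeotopy gives a $(T\times L,P)$-small deformation whose end equals $G'$ near $T\times A'$.

Near $T\times A'$ the homotopy $J^s$ is now a loop. It is trivial near the deformation retract $T\times A_1$, so it can be made constant. Where $\kappa=0$, only the middle stage occurs, and every stage is adapted to $A'$.
\end{proof}

\section{Enlarging the target}\label{sec:target}

\begin{proposition}\label{prop:target}
Let $P'\Subset P''\subset P_*$ be closed balls, and let $D\Subset P''$ be compact and polynomially convex. Assume that $G$ is good over $(T\times D)\cup(Q\times P'')$, and that $F^{-1}(P_*)\subset T\times X_0$. For some neighbourhood $L$ of $F^{-1}(D)$ there is an $(L,D)$-small deformation, fixed near $Q$, whose end is good over $P'$. During the deformation, $F^{-1}(P_*)$ stays in an arbitrarily small neighbourhood of its initial position.
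\end{proposition}

\begin{proof}
We proceed by caps and handles in the interior of $P''$. We start from a neighbourhood of $D$ over which $G$ is good, and we choose $L$ so small that the caps miss $F(L)$.

\emph{A cap step.} Let the step lead from $D_1$ to $D_2$. We use its global coordinates $(\zeta,w)$, so its cap is $B=D_2\cap\{\re\zeta\ge0\}$. Put $\Dcal=(T\times D_1)\cup(Q_2\times D_2)$. Choose a holomorphically convex neighbourhood $A$ of $F^{-1}(\Dcal)$ to which $G$ is adapted, with $F(A)\subset P''$. The obstacle is
\[
 E=F\bigl((T\times X)\setminus\mathring A\bigr).
\]
It misses $\Dcal$. Choose $B^*$ and $h$ as in the previous section, so that the cross-section of $B^*$ at the height $h$ is free. Let $M$ contain the free set $(T\times D_2)\cap\{\re\zeta\le h\}$ and a neighbourhood of
\[
 \Dcal^-=\bigl(T\times(D_2\cap\{\re\zeta\le5/2\})\bigr)\cup(Q_1\times D_2).
\]

Make the first move $\Xi_1$ of Lemma \ref{lem:moves}, and regard $\Xi_1^{-1}$ as a change of coordinates. Since $E$ is unbounded, the other two moves need some preparation. Let $\mathbb B$ be a ball which, in the new coordinates, contains $P_*$ and all the compact sets in the proof of that lemma.

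There is a smooth family of points $q_t\notin F_t(X)$ lying far outside $\mathbb B$. Indeed, take $q_t=G_t(x_0,v)$ with $x_0$ far out in $X$ and $v\ne0$ small. There is also a family of diffeomorphisms $\iota_t:\C^N\to\{|z|<|q_t|\}$ with the following properties. They are isotopic to the identity through embeddings fixed on $\mathbb B$. Outside a compact set, they map the region $\{\re\zeta\le|z|/2\}$ into a neighbourhood of $q_t$ which misses $F_t(X)$. To construct them, rotate the large spheres, contract their parts lying in this region towards the direction of $q_t$, and then compress the radius. The rotations can be chosen smoothly in $t$, as $T$ is a cube.

The function $\zeta$ is proper on $\iota^{-1}(E)$. We mollify $F$ in $t$ and perturb it by a cut-off version of an automorphism from Lemma \ref{lem:gp}. After this, the relevant part of $\iota^{-1}(E)$ is thin and in general position. The two vertical moves now give an automorphism $\Xi$, close to the identity on $M$, such that $\iota\circ\Xi(T\times D_2)$ misses $E$.

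By isotopy extension, there is a diffeotopy with compact support outside $\mathbb B$ whose end $\tilde\iota$ agrees with $\iota$ on $\Xi(T\times D_2)$. Replace $G$ by $\tilde\iota^{-1}\circ G$. This affects neither $G$ near $A$ nor $F^{-1}(P_*)$. In the original coordinates we now have an automorphism $\Theta=\Xi_1\circ\Xi$, close to the identity on $M$, with
\[
 \Theta(T\times D_2)\cap E=\varnothing .
\]

Let $r^s$ be a diffeotopy supported in $P''$ which shrinks $T\times D_2$ into $\Dcal^-$, constructed as in the previous section. The segment from $r^1$ to $\Theta\circ r^1$, followed by $\Theta\circ r^{1-s}$, is an isotopy of a neighbourhood of $T\times D_2$ which avoids $E$. Extend it to a diffeotopy with compact support off $E$. Together with $r^s$, this gives a diffeotopy $H^s$ with $H^0={\rm Id}$ and $H^1=\Theta$ near $T\times D_2$. We may take every $H^s$ holomorphic and close to the identity near $F(L)\cup D$, and also near $D_2$ where $\kappa=0$.

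Deform $G$ to $(H^s)^{-1}\circ G$. This deformation is $(L,D)$-small. Outside $A$ it acts only through $r^s$, so $F^{-1}(P_*)$ does not grow. The new preimage of $D_2$ is
\[
 \{x\in A:\Theta^{-1}\circ F(x)\in D_2\}.
\]
This set is holomorphically convex and lies in $\mathring A$, and the new map equals $\Theta^{-1}\circ G$ near it. There the homotopy $J^s$ is the pullback by $G$ of the loop $H^s_*\Jst$ on $\Theta(T\times D_2)$. This loop is trivial on the deformation retract $\Theta(T\times(D_2\cap\{\re\zeta\le1\}))$, so it can be made constant. Hence the new $G$ is good over $D_2$.

\emph{A handle step.} Let the step lead from $D^+$ to $D_1\cup\Sigma$. Choose a ball $P_1\Subset P''$ which contains $D^+\cup\Sigma$, and put
\begin{gather*}
 \Dcal=(T\times D_1)\cup(Q_1\times P_1),\qquad \Dcal^+=(T\times D^+)\cup(Q_2\times P''),\\
 K=F^{-1}(\Dcal),\qquad K^+=F^{-1}(\Dcal^+).
\end{gather*}
Then $G$ is adapted to $K^+$. We shall make $G$ holomorphic near $I=F^{-1}(T\times\Sigma)$, while controlling the hull of $K\cup I$. Write $R=G^{-1}$ and $Y=F(T\times X)$.

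Push $J^s$ forward by $G$, and cut off the homotopy parameter in a thin neighbourhood of $Y$. This gives a family of almost complex structures on $\C^N$ which equals $G_*J_Z$ near $Y$ and is homotopic to $\Jst$ relative to a neighbourhood of $\Dcal^+$. Apply (R3) to it and to $\Sigma$, and replace $G$ by $h^{-1}\circ G$. Now $R$ has complex linear differential at the points of $\Sigma$ near $Y$, and $J^s$ is constant at their images.

Let $\Rcal\subset Z$ be the image under $R$ of the part of $T\times\Sigma$ near $Y$. This is a family of totally real submanifolds, and $I=\Rcal\cap(T\times X)$. Any small perturbation of $\Rcal$ off $K^+$ comes from a small perturbation of $G$ which keeps $dR$ complex linear along $\Sigma$. So we may assume that $\Rcal$ is smooth, and transverse to $T\times X$ outside $K^+$. Then $I\setminus K^+$ is a manifold of dimension at most
\[
 d+N-2(N-n)\le d+n-2 ,
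\]
and its tangent spaces meet $TX$ in totally real subspaces.

Choose neighbourhoods $U_1\Subset U$ of $K$ in $Z$ such that $G(\overline U)$ lies in the interior of $\Dcal^+$. Let $\theta:Z\to[0,1]$ be smooth, supported in $U$, and equal to $1$ near $\overline U_1$. For $\epsilon>0$ define
\[
 u=0\ \text{ on }U_1,\qquad u=\max\{{\rm dist}(\cdot,\Rcal_t)^2-\epsilon\theta,\,0\}\ \text{ elsewhere}.
\]
The squared distance to a totally real submanifold is strongly plurisubharmonic near it. Hence, for small $\epsilon$, the function $u$ is continuous and fibrewise plurisubharmonic on a thin neighbourhood $V$ of $K\cup I$. This remains true, with the same $V$, after small smooth perturbations of $\Rcal$.

The set $K\cup(I\cap K^+)$ is holomorphically convex, being the preimage of $(\Dcal\cup\Sigma)\cap\Dcal^+$. Apply Lemma \ref{lem:real} to this set and to $I$, with support off $K^+$. Extend the resulting diffeomorphism to $Z$, and move $\Rcal$ by it. The image is still a family of totally real submanifolds, and the hull of $K\cup I$ now lies in $V$.

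Next, choose a compact neighbourhood $S$ of $Y\cap(\Dcal^+\cup\Sigma)$ in $\Dcal^+\cup\Sigma$ such that $S\cap\Dcal^+$ is holomorphically convex and $R$ is holomorphic near $S\cap\Dcal^+$. We may assume that $U$ and $V$ were chosen so thin in the normal directions that $G(\overline U)\subset\mathring S$. The set $S$ is holomorphically convex, by Mergelyan's theorem on $\Dcal^+\cup\Sigma$. Apply (R4) to $R$ on $S$; its values lie in the Stein manifold $Z|_{X_0}$. After this small perturbation, $G$ is holomorphic on $U$ and near $\Rcal\cap(T\times X)$, and $J^s$ can be made constant there.

The set $F^{-1}(\Dcal\cup\Sigma)$ lies in $U_1\cup\Rcal$, and by (H1) its hull still lies in $V$. The function $u$ vanishes on this set, so by (H2) it vanishes on the hull. Thus the hull lies in $U\cup(\Rcal\cap(T\times X))$, and $G$ is good over $D_1\cup\Sigma$. Throughout the step $G$ was good over $\Dcal$. Apart from small perturbations, only diffeotopies supported in $P''\setminus\Dcal^+$ were used.
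\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We return to a general parameter space $T$. Let $G$ be adapted to all of $X$ for $t$ in a neighbourhood of $Q$. All deformations below are fixed on a given smaller neighbourhood of $Q$.

\begin{proposition}\label{prop:global}
\begin{enumerate}[\rm (a)]
\item Let $G$ be adapted to a holomorphically convex set $L\subset T\times X$. Let $P$ be a closed ball, or empty, with $F^{-1}(P)\subset\mathring L$. For every $c\in\R$ there is an $(L,P)$-small deformation whose end is adapted to $\{\rho\le c\}$.
\item Let $G$ be good over a holomorphically convex set $D\subset T\times\C^N$, and let $P'$ be a closed ball. For some neighbourhood $L$ of $F^{-1}(D)$ there is an $(L,D)$-small deformation whose end is good over $P'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Cover $T$ by small closed cubes which fall into $m=2^d$ classes, such that slightly larger concentric cubes are disjoint within each class. We treat the classes in turn. Over an enlarged cube we apply Proposition \ref{prop:source} or \ref{prop:target}, adding to $Q$ the cubes treated earlier. We then multiply the deformation parameter by a cut-off function which equals $1$ near the cube. The sets used in the local models are chosen as follows.

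(a) We may assume that $L\subset\{\rho<c\}$. Choose holomorphically convex sets $L^0\Supset\dots\Supset L^m\supset L$ such that $G$ is adapted to $L^0\subset\{\rho<c\}$. Choose also numbers $c_0>\dots>c_m=c$. If the cubes are small enough, each cube of the $i$-th class has a local model with a holomorphically convex set $L_*$, independent of $t$, such that
\[
 L^i_t\subset L_*\subset L^{i-1}_t,\qquad \{\rho_t\le c_i\}\subset X_0\Subset\{\rho_t<c_{i-1}\}.
\]
After the $i$-th class, $G$ is adapted to $L^i$. Over the cubes treated so far it is also adapted to $\{\rho\le c_i\}$.

(b) Choose holomorphically convex sets $D^0\Supset\dots\Supset D^m\Supset D$ such that $G$ is good over $D^0$. Choose balls $P^0\Supset\dots\Supset P^m\supset P'\cup D^0$. Take local models with $F^{-1}(P^0)\subset T\times X_0$; by Proposition \ref{prop:target}, this inclusion persists. Over a cube of the $i$-th class, use the balls $P^i\Subset P^{i-1}\subset P^0$ and a fixed polynomially convex set between $D^i_t$ and $D^{i-1}_t$. For $L$ take a holomorphically convex neighbourhood of $F^{-1}(D)$ which is mapped into the interior of $D^m$.
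\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $G_0$ be the tube constructed in Section \ref{sec:prelim}. Let $L_0$ be a holomorphically convex neighbourhood of $K$ to which $G_0$ is adapted, and put $P_0=\varnothing$.

Suppose that $G_j$ is adapted to a holomorphically convex set $L_j$, and that $F_j^{-1}(P_j)\subset\mathring L_j$. Choose $c\ge j$ with $L_j\subset M=\{\rho\le c\}$. By Proposition \ref{prop:global}(a), we can make $G_j$ adapted to $A=\{\rho\le c+1\}$.

Let $U$ be a neighbourhood of $P_j\cup F(M)$ with $F^{-1}(\overline U)\subset\mathring A$. Apply Lemma \ref{lem:hull} successively over finitely many cubes, cutting off the perturbations in $t$. By (H1), this brings the hull $D$ of $P_j\cup F(M)$ into $U$, except over the neighbourhood of $Q$ where $G$ is adapted to all of $X$. In either case, $G$ is now good over $D$.

Choose a ball $P_{j+1}$, centred at $0$ and of radius at least $j+1$, whose interior contains $D$. Proposition \ref{prop:global}(b) gives $G_{j+1}$, which is good over $P_{j+1}$ and maps $M$ into $P_{j+1}$. Let $L_{j+1}\supset M$ be a holomorphically convex neighbourhood of $F_{j+1}^{-1}(P_{j+1})$ to which $G_{j+1}$ is adapted. The whole deformation from $G_j$ to $G_{j+1}$ is $(L_j,P_j)$-small.

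The sets $L_j$ exhaust $T\times X$. We choose the errors to decrease so fast that three things hold: the concatenated deformation converges uniformly on compact sets, the limit is an injective immersion on each fibre of each $L_j$, and every stage after $G_j$ maps the complement of $L_j$ outside $P_j$. The limit is then $\Jscr$-holomorphic, and the entire deformation is proper. The homotopies $J^s$ are eventually constant on each compact set. This proves the theorem.
\end{proof}

For the applications we need a lemma from differential topology.

\begin{lemma}\label{lem:smooth}
Let $X$ carry a Stein structure of dimension $n$. Let $u:TX\to\R^m$ be fibrewise injective and linear, where $m>2n$. Then there is a proper smooth embedding $X\to\R^{m+1}$ whose differential is homotopic to $u$ through fibrewise injective maps.
\end{lemma}

\begin{proof}
By the Smale--Hirsch theorem there is an immersion $g:X\to\R^m$ with $dg$ homotopic to $u$. Let $\varrho$ be a Morse exhaustion function with indices at most $n$. Let $X_1\subset X_2\subset\cdots$ be regular sublevel sets exhausting $X$.

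Suppose that $g$ is injective on $X_j$. The descending manifolds in $X_{j+1}$ form a compact set of dimension at most $n$. Since $m>2n$, a small perturbation makes $g$ injective on this set, and hence near it. Let $h_s$ be the negative gradient flow of $\varrho$. For large $s$, the map $g\circ h_s$ is injective on $X_{j+1}$.

Since $h_s(X_j)\subset X_j$, our regular homotopy restricts to an isotopy of $X_j$. We undo that isotopy by an ambient one. Thus $g$ is regularly homotopic, relative to $X_j$, to an immersion which is injective on $X_{j+1}$. In the limit $g$ is injective, and $(g,\varrho)$ is the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dim}]
By Theorem \ref{th:main} it suffices to find a formal embedding. We shall take $F$ independent of $t$. Recall that $X$ has the homotopy type of a complex of dimension at most $n$.

(a) The space of injective linear maps $\R^{2n}\to\R^{2N-1}$ is $(2N-2n-2)$-connected. Since $n\le2N-2n-1$, Lemma \ref{lem:smooth} gives a proper embedding $F:X\to\C^N$. The spaces of real and of complex linear injections $\C^n\to\C^N$ are both $(2N-2n-1)$-connected. By assumption, $n+\dim T\le2N-2n-1$. Hence $dF$ is homotopic over $T\times X$ to a family of $J_t$-linear injections.

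(b), (c) There is a fibrewise injective $\C$-linear map $u:TX\otimes\C\to\C^{N-1}$. In case (c) this is clear. In case (b) it holds because the space of linear injections $\C^{2n}\to\C^{N-1}$ is $2[n/2]$-connected. Lemma \ref{lem:smooth} gives a proper embedding $F:X\to\C^N$ with $dF$ homotopic to $u|_{TX}$. The maps
\[
 v\mapsto u(v-isJ_tv),\qquad 0\le s\le1,
\]
are injective on $TX$, and the last of them is $J_t$-linear.

Finally, $c_1(TX\otimes\C)=0$. If $n\le3$, this implies that $TX\otimes\C$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:whe}]
A constant family is tame. Take a map from a closed disc to the space of formal embeddings which is holomorphic on the boundary sphere. Make it radially constant near the sphere, and apply Theorem \ref{th:main}. This shows that all relative homotopy groups vanish, and that every component contains a holomorphic embedding.

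Let $N\ge2n+1$. Any two proper maps $X\to\R^{2N}$ are properly homotopic, because $2n+1<2N-1$. A generic proper homotopy between two embeddings is an isotopy, because $4n+1<2N$. The formal data extend over this isotopy as in part (a) above, because $n+1\le2N-2n-1$.
\end{proof}

\section{Open problems}

The assumption $N\ge n+2$ was used to make the obstacles thin, and in Lemma \ref{lem:real}. In codimension one our induction would end with obstacles in $\C$, whose complements are in general hyperbolic.

\begin{problem}
Which form of Theorem \ref{th:main} holds for $N=n+1$?
\end{problem}

The next question is what remains of \cite[Problem 10.2]{FS} for embeddings over finite complexes. It is open only when $n\ge4$, $\dim T>n+1$, and $TX\otimes\C$ is nontrivial.

\begin{problem}
Does every tame family admit a formal embedding in $\C^{2n+1}$?
\end{problem}

Our construction relies on partitions of unity in $t$, so it does not apply to complex parameters.

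\begin{problem}
Is there an analogue of Theorem \ref{th:main} for holomorphic families with Stein total space, with holomorphic dependence on the parameter?
\end{problem}

\end{document}
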